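\documentclass[11pt,letterpaper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{claim}[thm]{Claim}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf Z}
\newcommand{\CC}{\mathbf C}
\newcommand{\D}{\mathcal D}
\newcommand{\NN}{\mathcal N}
\newcommand{\acts}{\curvearrowright}
\newcommand{\bb}{\beta_1^{(2)}}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\Cay}{Cay}
\DeclareMathOperator{\spn}{span}

\title{Cost of locally indicable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that $\cost(\Gamma)-1=\bb(\Gamma)$ for every countably infinite, virtually locally indicable group $\Gamma$. This extends the theorem of Poulin and Wr\'obel on one-relator groups. We also show that their theorem cannot be upgraded to fixed price: a generic two-generator one-relator group has cost $1$, but its Bernoulli shift has cost greater than $1$.
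\end{abstract}
\maketitle

\section{Introduction}

Every countably infinite group satisfies $\bb(\Gamma)\le\cost(\Gamma)-1$, by a theorem of Gaboriau \cite{Ga02}. No group is known for which the inequality is strict.

\begin{question}[Gaboriau]\label{q}
Does $\cost(\Gamma)-1=\bb(\Gamma)$ hold for all countably infinite groups?
\end{question}

The answer is yes for treeable groups \cite{Ga00} and for Kazhdan groups \cite{HP}. Kielak's fibering theorem \cite{Kie} gives it for finitely generated virtually RFRS groups with $\bb=0$. Poulin and Wr\'obel \cite{PW} recently proved it for one-relator groups and for groups with a finite reducible presentation without proper powers. Donoso-Echenique and Silva \cite{DS} then proved it for few-relator random groups.

A group is \textbf{locally indicable} if each of its nontrivial finitely generated subgroups maps onto $\Z$. The groups treated in \cite{Kie,PW,DS} and listed above all have a locally indicable subgroup of finite index. We show that this property alone is enough.

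\begin{thm}\label{thm:main}
Let $\Gamma$ be a countably infinite, virtually locally indicable group. Then
\[\cost(\Gamma)-1=\bb(\Gamma).\]
\end{thm}

The group need not be finitely generated. One-relator groups are locally indicable when torsion-free \cite{Br,How} and virtually free-by-cyclic otherwise \cite{KL}. So Theorem \ref{thm:main}, with the value of $\bb$ found in \cite{DL}, contains the main theorem of \cite{PW}. It shows that the hypothesis $\bb(\Lambda)=\cost(\Lambda)-1$ in their theorem on one-relator products \cite[Theorem 4.2]{PW} holds whenever $\Lambda$ is infinite. It also covers all countably infinite virtually special, virtually RFRS and bi-orderable groups, whatever the value of $\bb$.

Under a residual hypothesis the construction can be carried out in finite quotients. Write $d(\Delta)$ for the least number of generators of $\Delta$.

\begin{thm}\label{thm:rg}
Let $\Gamma$ be infinite, finitely generated and virtually residually torsion-free nilpotent. Then
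\[\inf_{[\Gamma:\Delta]<\infty}\frac{d(\Delta)-1}{[\Gamma:\Delta]}=\bb(\Gamma).\]
\end{thm}

This applies to infinite finitely generated virtually special groups. The case $\bb=0$ follows from \cite{Kie}, and the case of few-relator random groups is in \cite{DS}.

A group has \textit{fixed price} if all its free pmp actions have the same cost. Fixed price is left open for one-relator groups in \cite{PW} and for few-relator random groups in \cite{DS}. We show that it can fail in both classes.

\begin{thm}\label{thm:bern}
Let $\Gamma=\langle S\mid R\rangle$ be a finite $C'(1/150)$ presentation with $|S|\ge2$ and $R\neq\emptyset$. Assume that the relators have a common length $\ell\ge150$ and are not proper powers. Then the Bernoulli shift $\Gamma\acts[0,1]^\Gamma$ has cost strictly greater than $1$.
\end{thm}

\begin{cor}\label{cor:price}
For every $n\ge2$ there is a torsion-free hyperbolic one-relator group on $n$ generators without fixed price. Asymptotically almost surely, a few-relator random group with $n\ge 2$ generators and $m\ge n-1$ relators does not have fixed price.
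\end{cor}

The first group without fixed price was given by OpenAI \cite{OAI}. It contains $\mathbf F_{100}\times\Z$, so it is not hyperbolic.

\subsection{Methods of bounding cost}
Poulin and Wr\'obel remove one edge from almost every copy of a relator and reroute around that copy. The rerouting terminates because they keep sparse barriers, built from homomorphisms of subgroups onto $\Z$. We use their barriers, but apply them to a linear dependence over the Linnell division ring in place of a relator. This division ring is available by the work of Jaikin-Zapirain and L\'opez-\'Alvarez \cite{JL}. Theorem \ref{thm:sparse} converts any such dependence into a finite one, with an error supported on a sparse invariant random set. Its proof is an induction on the complexity of rational expressions. That method is due to Hughes \cite{Hu} and was developed in \cite{DHS,JL}. We give a self-contained version using ordinals.

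For Theorem \ref{thm:bern} we follow the strategy of \cite{OAI}, which combines the shortening moves of Arzhantseva and Ol'shanskii \cite{AO} with the saturation of an exceptional set. In \cite{OAI} this is done in finite permutation models of a free factor of an amalgam. We work in the Bernoulli shift itself, and control the saturation with a theorem of Fr\k{a}czyk \cite{Fr}, who suggested that it might bound the cost of hyperbolic groups from below. No result of \cite{OAI} is used.

We do not settle Question \ref{q} in general. Our induction needs a division ring, and it needs a map onto $\Z$ from each subgroup that it meets.

\section{Preliminaries}

\subsection{Cost and invariant random sets}
A \textbf{graphing} of a free pmp action on $(X,\mu)$ is a Borel graph whose components are almost surely the orbits. Its cost is half its average degree. The cost of the action is the infimum over its graphings, and $\cost(\Gamma)$ is the infimum over free pmp actions. Equivalently, $\cost(\Gamma)$ is the infimum of half the expected degree of $1$ over invariant random connected graphs with vertex set $\Gamma$ \cite[Proposition 29.5]{KM}. Passing to a subgroup of finite index multiplies both $\cost-1$ and $\bb$ by the index \cite{Ga00,Lu}.

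The graph $\Cay(\Gamma,S)$ has an edge $(g,gs)$ labeled $s$ for each $g\in\Gamma$ and $s\in S$. A random set $Y\subseteq\Gamma$ is \textbf{invariant} if its law is preserved by left translation. Its \textbf{density} is then $\mathbf P(1\in Y)$. For finite $F\subseteq\Gamma$, the set $YF$ is invariant, with density at most $|F|$ times that of $Y$.

\subsection{The Linnell division ring}\label{sec:linnell}
Let $\mathcal U(\Gamma)$ be the algebra of operators affiliated with the von Neumann algebra $L(\Gamma)$. Let $\D(\Gamma)$ be the division closure of $\CC\Gamma$ in $\mathcal U(\Gamma)$. The following is a standard form of the strong Atiyah conjecture for locally indicable groups; see \cite[Chapter 10]{Lu} for the translation.

\begin{thm}[\cite{JL}]\label{thm:JL}
If $\Gamma$ is locally indicable, then $\D(\Gamma)$ is a division ring and $\bb(\Gamma)=\dim_{\D(\Gamma)}H_1(\Gamma;\D(\Gamma))$.
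\end{thm}

For $H\le\Gamma$, the ring $\D(H)$ is then the division subring generated by $\CC H$. Representatives $r$ of distinct cosets $Hr$ are left linearly independent over $\D(H)$. Indeed, $\mathcal U(H)$ is the Ore localization of $L(H)$, so we may clear denominators in a relation $\sum a_rr=0$. Its terms then lie in the orthogonal subspaces $\ell^2(Hr)$.

Suppose $\phi:H\to\Z$ has kernel $N$ and $\phi(t)=1$. By this independence, $\D(N)$ and $t^{\pm1}$ generate a skew Laurent polynomial ring. It is an Ore domain with division ring of fractions $\D(H)$. Hence $\D(H)$ embeds in the skew Laurent series ring $\D(N)((t))$, and each $a\in\D(H)$ has an expansion
\[a=\sum_{i\ge i_0}a_i,\qquad a_i\in\D(N)t^i.\]
We call the $a_i$ the \textbf{components} of $a$.

\subsection{Small cancellation and sparse sets}
The next two results are used only in Section \ref{sec:price}. The first is Greendlinger's lemma.

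\begin{thm}[{\cite[Theorem V.4.4]{LS}}]\label{thm:green}
Suppose a symmetrized set of relators in a free group satisfies $C'(\lambda)$ with $\lambda\le1/6$. Then every nontrivial reduced word in its normal closure contains a subword of some relator $r$ of length greater than $(1-3\lambda)|r|$.
\end{thm}

We apply it when the relators have lengths in $(3\ell/4,\ell]$ and the pieces have length at most $p\le\ell/150$. Taking $\lambda=4p/(3\ell)$, the subword omits fewer than $4p$ letters of $r$.

\begin{thm}[{\cite[Theorem 1.9]{Fr}}]\label{thm:fr}
Let $\Gamma$ be an exact group, for example a hyperbolic group, and let $(X,\mu)$ be its Bernoulli shift, written as a right action. For every finite $T\subseteq\Gamma$ and $\theta>0$ there is $\eta>0$ with the following property. If $U\subseteq X$ and $\mu(U)\le\eta$, then in some pmp extension of the action there is a set $C\subseteq U$ of measure at most $\theta\mu(U)$ such that the edges $(x,xg)$, $g\in T$, induce a graph with finite components on $U-C$.
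\end{thm}

In \cite{Fr}, $C$ is an invariant random set coupled with the random set defined by $U$. The extension above is the relatively independent joining of that coupling with $X$.

\section{Rational expressions and sparse spanning}

In this section $\Gamma$ is countable and locally indicable, and $\D=\D(\Gamma)$.

The basic example is $\Gamma=\langle t\rangle$. The element $1$ is a multiple of $1-t$ over $\D$, though not over $\CC\Gamma$. Truncating the series for $(1-t)^{-1}$ gives
\[1=(1+t+\dots+t^{k-1})(1-t)+t^k.\]
Given a random coset $Y$ of $\langle t^n\rangle$, we can choose $k$ so that the error $t^k$ lies in $Y$. In general the truncated series still has coefficients in $\D(N)$, and these must be truncated in turn. We first introduce a weight which forces this process to stop.

\begin{definition}
Monomials and denominators are finite formal expressions with values in $\D$, defined by simultaneous recursion.
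\begin{enumerate}
\item A \textbf{monomial} is an expression $\tau=\lambda\sigma_1^{-1}\cdots\sigma_k^{-1}g$, where $\lambda\in\CC^\times$, $k\ge0$, the $\sigma_i$ are denominators and $g\in\Gamma$. We call $g$ its \textbf{tail}.
\item A \textbf{denominator} is a finite formal sum of monomials which has nonzero value and in which some monomial has tail $1$.
\end{enumerate}
Let $H(\tau)$ be the subgroup generated by all tails occurring, at any depth, inside $\sigma_1,\dots,\sigma_k$. The \textbf{weights} of a monomial and of a formal sum of monomials are the ordinals
\[|\tau|=\omega^{\|\sigma_1\|}\oplus\dots\oplus\omega^{\|\sigma_k\|},\qquad
\|\tau_1+\dots+\tau_r\|=\omega^{|\tau_1|}\oplus\dots\oplus\omega^{|\tau_r|}.\]
\end{definition}

Here $\oplus$ is the natural sum of ordinals, and an empty sum is $0$. The natural sum is commutative, associative and strictly increasing in each argument, and the ordinals below $\omega^\alpha$ are closed under it. In particular, the weight of a formal sum drops if a monomial is deleted, or is replaced by finitely many monomials of smaller weight.

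The group $H(\tau)$ is finitely generated, and the value of $\tau$ lies in $\D(H(\tau))g$. Conjugating all tails at all depths by one element of $\Gamma$ conjugates the value and preserves the weight. Moving tails to the right in this way, we write a product $\tau\tau'$ as a monomial of weight $|\tau|\oplus|\tau'|$.

Let $\sigma$ be a formal sum with nonzero value, and let $g$ be the tail of one of its monomials. Then $g^{-1}\sigma$ is a denominator, so $\sigma^{-1}=(g^{-1}\sigma)^{-1}g^{-1}$ is a monomial of weight $\omega^{\|\sigma\|}$. Thus the values of formal sums form a division ring containing $\CC\Gamma$. Every element of $\D$ is therefore a finite sum of monomials.

\begin{lemma}\label{lem:expand}
Let $H\le\Gamma$, and let $\phi:H\to\Z$ be a surjection with kernel $N$. Let $\tau$ be a monomial with tail $g\in H$ and with $H(\tau)\le H$.
\begin{enumerate}
\item If $H(\tau)\le N$, then $\tau$ has a single nonzero component, in degree $\phi(g)$.
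\item Otherwise, each component of $\tau$ is a finite, possibly empty, sum of monomials of weight less than $|\tau|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is immediate. We prove (2) by induction on the depth of $\tau=\lambda\sigma_1^{-1}\cdots\sigma_k^{-1}g$. Call a denominator \emph{flat} if all its tails, at all depths, lie in $N$. The inverse of a flat denominator lies in $\D(N)$. By assumption some $\sigma_i$ is not flat.

Let $\sigma=\tau_1+\dots+\tau_r$ be a denominator of $\tau$ which is not flat. We write its component of degree $i$ as a formal sum $\sigma^{(i)}$, as follows. If $H(\tau_j)\le N$, then $\tau_j$ contributes itself or nothing. Otherwise, by induction, it contributes finitely many monomials of smaller weight. So $\|\sigma^{(i)}\|<\|\sigma\|$, unless every $\tau_j$ has $H(\tau_j)\le N$ and a tail of degree $i$. In that case $i=0$, because some tail is $1$, and then $\sigma$ is flat. Hence $\|\sigma^{(i)}\|<\|\sigma\|$ for all $i$.

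Let $d$ be least such that $\sigma^{(d)}$ has nonzero value. In the Laurent series ring,
\[\sigma^{-1}=\sum_{n\ge0}\Big(-(\sigma^{(d)})^{-1}\sum_{i>d}\sigma^{(i)}\Big)^n(\sigma^{(d)})^{-1}.\]
Each component of $\sigma^{-1}$ is thus a finite signed sum of finite products, whose factors are $(\sigma^{(d)})^{-1}$ and monomials $\tau'$ of the sums $\sigma^{(i)}$. The first factor has weight $\omega^{\|\sigma^{(d)}\|}<\omega^{\|\sigma\|}$. The others satisfy $|\tau'|\le\|\sigma^{(i)}\|<\|\sigma\|\le\omega^{\|\sigma\|}$. So each product is a monomial of weight less than $\omega^{\|\sigma\|}$.

Now multiply out the expansions of the factors of $\tau$. Each component is a finite sum of monomials of weight $\alpha_1\oplus\dots\oplus\alpha_k$, where $\alpha_i\le\omega^{\|\sigma_i\|}$, with strict inequality when $\sigma_i$ is not flat. These weights are less than $|\tau|$.
\end{proof}

Below, $\spn$ denotes the span over $\CC$.

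\begin{thm}\label{thm:sparse}
Let $P$ be a free left $\CC\Gamma$-module with finite basis $E$, and let $u,v_1,\dots,v_m\in P$. Suppose that $u\in\sum_j\D v_j$ in $\D\otimes_{\CC\Gamma}P$. Then for every $\varepsilon>0$ there is an invariant random set $Y\subseteq\Gamma$ of density at most $\varepsilon$ such that, almost surely,
\[u\in\sum_j\CC\Gamma v_j+\spn(YE).\]
\end{thm}

\begin{proof}
After repeating or omitting some $v_j$, we may write $u=\sum_j\tau_jv_j$ with each $\tau_j$ a monomial. We induct on $\|\tau_1+\dots+\tau_m\|$, for all $P$, $u$ and $v_j$ at once. Absorbing the tail of $\tau_j$ into $v_j$, we may assume that every $\tau_j$ has tail $1$.

Let $H$ be generated by the groups $H(\tau_j)$. If $H$ is trivial, the $\tau_j$ are scalars and $Y=\emptyset$ works. Otherwise choose a surjection $\phi:H\to\Z$, with kernel $N$, and $t\in H$ with $\phi(t)=1$.

\smallskip\noindent\emph{Truncation.}
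Fix representatives $r$ of the cosets $Hr$. Define $h:\Gamma\to\Z$ by $h(xr)=\phi(x)$ for $x\in H$. Let $\pi_k:P\to P$ be the linear map which, for $g\in\Gamma$ and $e\in E$, fixes $ge$ if $h(g)<k$ and kills it otherwise. It is $\CC N$-linear. Choose a finite $F\subseteq\Gamma$ with $u,v_j\in\spn(FE)$, and an integer $c$ with $|h|\le c$ on $F$.

By the linear independence in Section \ref{sec:linnell}, the identity $u=\sum\tau_jv_j$ already holds in $\D(H)\otimes_{\CC H}P$. Expand $\tau_j=\sum_ib_{j,i}t^i$ with $b_{j,i}\in\D(N)$. Fix $k>c$, so that $\pi_k(u)=u$. Comparing the coefficients of $t^lre$ for $l<k$ gives the finite identity
\begin{equation}\label{eq:trunc}
u=\sum_j\sum_{i<k+c}b_{j,i}\,\pi_k(t^iv_j)\qquad\text{in }\D(N)\otimes_{\CC N}P.
\end{equation}
If $H(\tau_j)\le N$, the only nonzero $b_{j,i}$ is $b_{j,0}=\tau_j$. For every other $j$, Lemma \ref{lem:expand} writes each $b_{j,i}$ as a finite sum of monomials of weight less than $|\tau_j|$. There is at least one such $j$, since $H\ne N$. So the coefficients in \eqref{eq:trunc} have smaller total weight than the original ones.

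\smallskip\noindent\emph{Induction.}
The $\CC\Gamma$-module $P'=\CC\Gamma\otimes_{\CC N}P$ is free. Extending scalars turns \eqref{eq:trunc} into an identity in $\D\otimes_{\CC\Gamma}P'$ between $1\otimes u$ and the vectors $1\otimes\pi_k(t^iv_j)$. These finitely many vectors lie in a free summand with basis $1\otimes F_kE$, for some finite $F_k\subseteq\Gamma$. The induction hypothesis gives an invariant random set $Y_k'$, of density as small as we like, such that almost surely
\[1\otimes u\in\sum_{j,i}\CC\Gamma\otimes\pi_k(t^iv_j)+\spn(Y_k'\otimes F_kE).\]
Apply the linear map $P'\to P$ which sends $g\otimes v$ to $gv$ if $g\in N$, and to $0$ otherwise. With $Y_k=Y_k'F_k$, we obtain almost surely
\begin{equation}\label{eq:ind}
u\in\spn\{\pi_k(xv_j):x\in H,\ 1\le j\le m\}+\spn(Y_kE).
\end{equation}
For each fixed $k>c$, the density of $Y_k$ can be made arbitrarily small.

\smallskip\noindent\emph{The barrier.}
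Choose $n$ with $|F|(2c+1)/n\le\varepsilon/2$. On each left coset of $H$ there are exactly $n$ functions $\psi$ to $\Z/n\Z$ satisfying $\psi(gx)=\psi(g)+\phi(x)$ for $x\in H$. Pick one uniformly and independently on each coset. This defines a random function $\psi$ on $\Gamma$ with invariant law. The set $W=\psi^{-1}(\{-c,\dots,c\})$ has density at most $(2c+1)/n$.

Take $Y_{c+1},\dots,Y_{c+n}$ of density at most $\varepsilon/(2n)$, independent of each other and of $\psi$. Then
\[Y=WF\cup Y_{c+1}\cup\dots\cup Y_{c+n}\]
is invariant and has density at most $\varepsilon$.

Given $\psi$, choose $k\in\{c+1,\dots,c+n\}$ with $\psi(1)+k\equiv0\pmod n$. Let $x\in H$. If $|\phi(x)-k|>c$, then $\pi_k(xv_j)$ is $xv_j$ or $0$. If $|\phi(x)-k|\le c$, then $x\in W$, because $\psi(x)\equiv\phi(x)-k$. In that case $\pi_k(xv_j)\in\spn(xFE)\subseteq\spn(YE)$. The theorem now follows from \eqref{eq:ind}.
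\end{proof}

\section{Applications to cost and rank gradient}

We apply Theorem \ref{thm:sparse} to the edges of a Cayley graph. The resulting graph can be found inside any prescribed Cayley graph.

\begin{thm}\label{thm:subgraph}
Let $\Gamma$ be a nontrivial countable locally indicable group, $S$ a generating set, and $\varepsilon>0$. There is an invariant random connected spanning subgraph $\mathcal G$ of $\Cay(\Gamma,S)$ with
\[\sum_{s\in S}\mathbf P\big((1,s)\in\mathcal G\big)\le1+\bb(\Gamma)+\varepsilon.\]
\end{thm}

\begin{proof}
Let $P$ be the free $\CC\Gamma$-module with basis $(e_s)_{s\in S}$, and identify $ge_s$ with the edge $(g,gs)$. The boundary map $\partial(ge_s)=gs-g$ maps $P$ onto the augmentation ideal $I$. Since $\Gamma$ is nontrivial and $\D=\D(\Gamma)$ is a division ring, there is an exact sequence
\[0\to H_1(\Gamma;\D)\to\D\otimes_{\CC\Gamma}I\to\D\to0.\]
By Theorem \ref{thm:JL}, the middle term has dimension $1+\bb(\Gamma)$. It is spanned by the elements $1\otimes(s-1)$. Choose $B\subseteq S$ indexing a basis, so that $|B|=1+\bb(\Gamma)$. Choose numbers $\varepsilon_s>0$ with $\sum_s\varepsilon_s\le\varepsilon$.

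Let $s\in S-B$. By right exactness, $e_s$ is a $\D$-linear combination of finitely many $e_b$, $b\in B$, and finitely many elements of $\ker\partial$. All these vectors involve only a finite set $S_s\subseteq S$ of labels. Theorem \ref{thm:sparse} gives an invariant random set $Y_s$, of density at most $\varepsilon_s/|S_s|$, such that almost surely
\begin{equation}\label{eq:edge}
e_s\in\ker\partial+\sum_{b\in B}\CC\Gamma e_b+\spn\{ye_r:y\in Y_s,\ r\in S_s\}.
\end{equation}

Take the $Y_s$ independent. Let $\mathcal G$ consist of all edges labeled by $B$, together with the edges $(y,yr)$ for $s\in S-B$, $y\in Y_s$ and $r\in S_s$. It is invariant and satisfies the stated bound.

By \eqref{eq:edge}, $s-1$ is a finite linear combination of boundaries of edges of $\mathcal G$. The coefficients of such a combination sum to zero on each component of $\mathcal G$. Hence $1$ and $s$ lie in the same component. By invariance, almost surely $g$ is joined to $gs$ for all $g\in\Gamma$ and $s\in S$, so $\mathcal G$ is connected.
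\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Passing to a subgroup of finite index, we may assume that $\Gamma$ is locally indicable. Theorem \ref{thm:subgraph} gives $\cost(\Gamma)\le1+\bb(\Gamma)$. The reverse inequality is \cite[Corollaire 3.23]{Ga02}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rg}]
The infimum is at least $\bb(\Gamma)$, since $[\Gamma:\Delta]\bb(\Gamma)=\bb(\Delta)\le d(\Delta)-1$. For the converse we may assume that $\Gamma$ is residually torsion-free nilpotent, and hence locally indicable.

Call a random set $Y$ \emph{periodic} if there is a subgroup $\Delta$ of finite index with $\Delta Y=Y$ almost surely. Periodicity is preserved by finite unions and by right multiplication by finite sets. We claim that $Y$ can be taken periodic in Theorem \ref{thm:sparse}. By the induction in its proof, it suffices to make $W$ periodic.

Choose a torsion-free nilpotent quotient $Q$ of $\Gamma$ in which $H$ has nontrivial image $\overline H$, and choose $\phi$ to factor through $\overline H$. By Mal'cev's theorem, every subgroup of the finitely generated nilpotent group $Q$ is closed in the profinite topology. Apply this to the kernel of $\overline H\to\Z/n\Z$. We obtain a normal subgroup $\Delta$ of finite index in $\Gamma$ with $\phi(H\cap\Delta)\subseteq n\Z$. Thus $\phi\bmod n$ extends to a homomorphism on $H\Delta$ which is trivial on $\Delta$. Define $\psi$ using the left cosets of $H\Delta$ in place of those of $H$. Then $\Delta W=W$, which proves the claim.

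Now take $S$ finite in Theorem \ref{thm:subgraph}. The graph $\mathcal G$ is almost surely preserved by a fixed subgroup $\Delta$ of finite index. For some realization, the quotient graph has $[\Gamma:\Delta]$ vertices and at most $(1+\bb(\Gamma)+\varepsilon)[\Gamma:\Delta]$ edges. Its fundamental group maps onto $\Delta$, since $\mathcal G$ is connected. Hence $d(\Delta)-1\le(\bb(\Gamma)+\varepsilon)[\Gamma:\Delta]$.
\end{proof}

\section{Failure of fixed price}\label{sec:price}

Fix $\Gamma=\langle S\mid R\rangle$ as in Theorem \ref{thm:bern}. It is torsion-free and hyperbolic. We may assume that no relator is a cyclic permutation of another relator or of its inverse. Put $m=|R|$ and $p=\lfloor\ell/150\rfloor\ge1$, so that pieces have length at most $p$.

Let $(X,\mu)$ be the free part of the Bernoulli shift, written as a right action. Each component of its Schreier graph is a copy of $\Cay(\Gamma,S)$. A \textbf{face} is a closed path labeled by a relator, and a \textbf{line} is a path $(xs^j)_{j\in\Z}$ with $s\in S$. We measure Borel families of edges, paths or faces by assigning a vertex to each member and integrating the resulting count over $X$. By invariance of $\mu$, the result does not depend on the assignment. We denote it by $\mu$ as well.

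The plan is as follows. A graphing of cost near $1$ can be replaced by a nearly shortest network, which branches and can be shortened only over a small set. We show that this set stays proper when saturated under faces. Greendlinger's lemma then forces the network to branch outside it.

\subsection{Saturating a sparse set}

\begin{lemma}\label{lem:faces}
Faces and lines are embedded. Two distinct faces that meet do so in a path of length at most $p$. A face and a line share at most $2p$ edges.
\end{lemma}

\begin{proof}
This is standard. No cyclic relator contains $s^{\pm(p+2)}$, since $s^{\pm(p+1)}$ would then be a piece. So Theorem \ref{thm:green} rules out nontrivial closed segments of lines, and nontrivial closed subpaths of faces of length at most $\ell/2$.

Let $\alpha$ be an arc of a face $f$, of length at most $\ell/2$. Let $\beta$ be a path with the same endpoints, which is either such an arc of a face $f'\ne f$ or a segment of a line. Suppose $\alpha\ne\beta$. Then the free reduction of $\alpha\beta^{-1}$ contains an arc of some face $f''$ of length greater than $\ell-4p$. Its part in $\beta$ is longer than $\ell/2-4p>p+1$, so $\beta$ is not on a line and $f''=f'$. By symmetry $f''=f$, a contradiction. Thus the intersections are connected. They are labeled by a piece or by a power of a generator, which gives the bounds.
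\end{proof}

Call a set of vertices of a face \textbf{spread} if their pairwise distances along the face are at least $6p$.

\begin{lemma}\label{lem:forest}
Let $\mathcal F'$ and $\mathcal F$ be sets of faces. For each $f\in\mathcal F'$, suppose we are given three spread vertices of $f$ and, through each of them, a face in $\mathcal F-\{f\}$. Then these three faces are distinct, and joining $f$ to them defines a bipartite forest on the disjoint union $\mathcal F'\sqcup\mathcal F$.
\end{lemma}

\begin{proof}
The three faces are distinct by Lemma \ref{lem:faces}. Suppose $f_1,g_1,\dots,f_k,g_k$ is a simple cycle, with $k\ge2$, $f_i\in\mathcal F'$ and $g_i\in\mathcal F$. Join the successive given vertices by shortest arcs $\alpha_i\subseteq f_i$ and $\beta_i\subseteq g_i$. This gives a closed path $\alpha_1\beta_1\cdots\alpha_k\beta_k$ in which each $\alpha_i$ has length at least $6p$.

Freely reduce this path around each $\beta_i$. An edge canceled from the end of $\alpha_i$ lies in $f_i\cap g_i$ or in $f_i\cap f_{i+1}$, so at most $2p$ edges are lost there. The same bound holds at the start of $\alpha_i$. We obtain a reduced closed path $\alpha_1'\beta_1'\cdots\alpha_k'\beta_k'$ in which each $\alpha_i'$ has length at least $2p$.

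By Theorem \ref{thm:green}, this path contains an arc $\gamma$ of a face $f$, of length greater than $\ell-4p$. If $\gamma$ contains all of some $\alpha_i'$, then $f=f_i$, so this happens for only one $i$. Then $\gamma$ lies in $\alpha_{i-1}'\beta_{i-1}'\alpha_i'\beta_i'\alpha_{i+1}'$, and the four outer arcs come from faces other than $f$. Otherwise $\gamma$ lies in some $\alpha_i'\beta_i'\alpha_{i+1}'$, whose arcs come from three distinct faces. In both cases $\gamma$ has length at most $\ell/2+4p<\ell-4p$, a contradiction.
\end{proof}

A set $I\subseteq X$ \textbf{crowds} a face if it contains three spread vertices of that face. It is \textbf{saturated} if it contains every vertex of every face that it crowds. Write $\overline J$ for the smallest saturated set containing $J$.

\begin{prop}\label{prop:sat}
There is $\varepsilon_0>0$ such that $\mu(\overline J)<1$ for every Borel set $J$ with $\mu(J)\le\varepsilon_0$.
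\end{prop}

\begin{proof}
Each vertex lies on $m\ell$ faces, so each face meets at most $K=m\ell^2$ faces. Apply Theorem \ref{thm:fr} with $T$ the ball of radius $\ell$ and $\theta=1/(10mK)$. We may take the resulting $\eta$ to be at most $1/(3\ell)$. Put $\varepsilon_0=\eta/(10m\ell)$.

Suppose that $\mu(J)\le\varepsilon_0$ and $\mu(\overline J)=1$. Put $\mathcal F_0=\emptyset$. Let $\mathcal F_{i+1}$ consist of the faces crowded by the union of $J$ and the vertices of $\mathcal F_i$. These families increase. Their union covers $\overline J-J$, so it has measure at least $(1-\varepsilon_0)/\ell>\eta$. Choose $i$ and a Borel family $\mathcal F$ with $\mathcal F_i\subseteq\mathcal F\subseteq\mathcal F_{i+1}$ and $\mu(\mathcal F)=\eta$.

Let $\mathcal F'$ consist of the faces in $\mathcal F$ which miss $J$. Then $\mu(\mathcal F')\ge0.9\eta$. Each $f\in\mathcal F'$ has three spread vertices on faces that appeared strictly before $f$, and those faces belong to $\mathcal F$. Making Borel choices, Lemma \ref{lem:forest} gives a forest with vertex measure at most $2\eta$ and edge measure at least $2.7\eta$.

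Let $U$ be the set of initial vertices of faces in $\mathcal F$, and take $C\subseteq U$ from Theorem \ref{thm:fr}. Lift the forest to the extension, and delete the faces whose initial vertex is in $C$. These faces have measure at most $m\theta\eta$. Each occurs at most twice in the forest, with degree at most $K$. So the deleted edges have measure at most $0.2\eta$.

Faces that meet have initial vertices at distance at most $\ell$. Hence the remaining forest has finite components, and its edge measure is at most its vertex measure. This gives $2.5\eta\le2\eta$, a contradiction.
\end{proof}

\subsection{Shortening networks}
A \textbf{network} is a Borel multigraph $\NN$ with a countable-to-one Borel map $\pi$ from its vertex set $V$ to $X$, such that the preimage of almost every orbit is a single nonempty component. We measure vertices, edges and paths of $\NN$ by counting over $X$, as above, and require the vertex and edge measures to be finite. The \textbf{excess} of $\NN$ is its edge measure minus its vertex measure. The length of an edge is the distance between the images of its endpoints in the Schreier graph. The \textbf{length} of $\NN$ is the integral of the lengths of its edges.

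\begin{proof}[Proof of Theorem \ref{thm:bern}]
Let $\varepsilon=\varepsilon_0/3$, and suppose that some graphing has cost less than $1+\varepsilon$. Keep its edges of length at most $r$, and add the Schreier edges whose endpoints these fail to connect. The measure of the added edges tends to $0$ as $r\to\infty$. So there is a network of finite length with excess at most $\varepsilon$.

Fix $\delta>0$ with $\delta+10\ell^3(\ell+1)\delta\le\varepsilon$. Among networks of excess at most $\varepsilon$, choose $\NN$ with length within $\delta$ of the infimum. Edges of length zero lie in the fibers of $\pi$, which are almost surely finite. Contracting and discarding these edges does not increase the excess. Subdividing the other edges along geodesics changes neither excess nor length. We may therefore assume that $\pi$ maps edges to Schreier edges.

The components of $\NN$ are infinite, since $\pi(V)$ has positive measure. Deleting all vertices of degree one gives a network with the same excess, so these vertices have measure at most $\delta$. The integral of $\deg-2$ over $V$ is twice the excess. Hence the image $I_0\subseteq X$ of the vertices of degree at least three satisfies
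\[\mu(I_0)\le2\varepsilon+\delta.\]

Given $I\subseteq X$, call a Schreier edge \emph{internal} if both its endpoints lie in $I$, and \emph{external} otherwise. We use the same words for the edges of $\NN$ above it. An \emph{$I$-shortcut} is a pair $(q,\gamma)$ such that:
\begin{enumerate}
\item $q$ is a simple path in $\NN$ with at most $\ell$ external edges, and its first and last edges are external;
\item $\gamma$ is a subpath of $q$ made of external edges, and its interior vertices have degree two in $\NN$;
\item the length of $\gamma$ exceeds the distance between the images of the endpoints of $q$.
\end{enumerate}

Starting from $I_0$, define $\Sigma_j$ and $I_{j+1}$ recursively. Let $\Sigma_j$ be the set of unoriented paths $\gamma$ occurring in $I_j$-shortcuts. Let $I_{j+1}$ be the saturation of the union of $I_j$ and the images of the vertices of these paths. Put $I=\bigcup_jI_j$ and $\Sigma=\bigcup_j\Sigma_j$. All these sets are Borel.

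The paths in $\Sigma_j$ are internal for $I_{j+1}$, so the $\Sigma_j$ are disjoint. The set $I$ is saturated. There is no $I$-shortcut: one would be an $I_j$-shortcut for all large $j$, and its path $\gamma$ would then be internal for $I$.

\begin{claim}\label{claim:few}
$\mu(\Sigma)\le10\ell^3\delta$.
\end{claim}

\begin{proof}[Proof of claim]
For $\gamma\in\Sigma_j$, choose an $I_j$-shortcut $(q_\gamma,\gamma)$ in a Borel way. Draw an arrow from $\gamma$ to each other member of $\Sigma$ containing an $I_j$-external edge of $q_\gamma$. An edge of $\NN$ lies in at most $\ell^2$ members of $\Sigma$, because these have length at most $\ell$ and interior vertices of degree two. So $\mu(\Sigma)$ is finite and all out-degrees are at most $\ell^3$.

The average total degree is at most $2\ell^3$, so at least half of $\Sigma$ has degree at most $4\ell^3$. That part has a Borel proper coloring with $4\ell^3+1$ colors \cite{KST}. We obtain a Borel set $\Sigma'\subseteq\Sigma$ spanning no arrow, with $\mu(\Sigma')\ge\mu(\Sigma)/(10\ell^3)$.

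For every $\gamma\in\Sigma'$, delete the edges and interior vertices of $\gamma$, and add one edge between the endpoints of $q_\gamma$. Since $\Sigma'$ spans no arrow, its members share no edge or interior vertex, and the endpoints of each $\gamma$ and $q_\gamma$ survive. The excess is unchanged, and the length drops by at least $\mu(\Sigma')$.

It remains to check connectivity. A simple path of $\NN$ between surviving vertices traverses all of any deleted path with which it shares an edge. So it suffices to reconnect the endpoints of each $\gamma\in\Sigma'\cap\Sigma_j$. We do this by induction on $j$, using the new edge and the two parts of $q_\gamma$ outside $\gamma$. If one of these parts traverses $\gamma'\in\Sigma'$, then the edges of $\gamma'$ are $I_j$-internal, as there is no arrow from $\gamma$ to $\gamma'$. Hence $\gamma'\in\Sigma_i$ for some $i<j$, and its endpoints are already reconnected.

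The result is a network of excess at most $\varepsilon$. By the choice of $\NN$, we get $\mu(\Sigma')\le\delta$.
\end{proof}

Let $J$ be the union of $I_0$ and the images of the vertices of $\Sigma$. Then $I=\overline J$, and Claim \ref{claim:few} gives $\mu(J)\le3\varepsilon=\varepsilon_0$. By Proposition \ref{prop:sat}, $\mu(I)<1$.

From now on, internal and external refer to $I$, and we work in one orbit. For a path $c$ in the Schreier graph, let $\hat c$ be the word listing its oriented external edges. We regard it as a word in the free group on the external edges. For a path $q$ in $\NN$, write $\hat q$ for the word of $\pi(q)$.

\begin{claim}\label{claim:line}
Let $q$ be a simple path in $\NN$, and let $L$ be a possibly trivial segment of a line with the same endpoints as $\pi(q)$. Then $\hat q=\hat L$ as words.
\end{claim}

\begin{proof}[Proof of claim]
Suppose two consecutive external edges $e,e'$ of $q$ have mutually inverse images. Then the subpath from $e$ to $e'$ has closed image, and it forms an $I$-shortcut with $\gamma=e$. So $\hat q$ is reduced. The word $\hat L$ is reduced too.

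Let $f$ be a face with $\hat f$ nonempty. It is not crowded by $I$, so a maximal spread subset of $I\cap f$ has at most two points. Thus $I\cap f$ is covered by two arcs of length $12p-2$, and $f$ has fewer than $24p$ internal edges. The word $\hat f$ therefore consists of more than $3\ell/4$ distinct edges. By Lemma \ref{lem:faces}, the pieces of the symmetrized family of these words have length at most $p$.

The closed path $\pi(q)L^{-1}$ is a product of conjugates of faces and their inverses. Hence $\hat q\hat L^{-1}$ lies in the normal closure of the words $\hat f$. Suppose that $\hat q\ne\hat L$. By Theorem \ref{thm:green}, the reduced form of $\hat q\hat L^{-1}$ contains a subword of a cyclic permutation of some $\hat f^{\pm1}$ omitting fewer than $4p$ letters. At most $2p$ of its letters come from $L$. So $\hat q$ contains such a subword omitting fewer than $6p$ letters.

Let $q'$ be the corresponding subpath of $q$, beginning and ending with external edges. Let $A$ be the corresponding arc of $f$. The complementary arc has length less than $6p+24p=30p$, and it joins the images of the endpoints of $q'$.

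Remove from $A$ the edges of the two arcs covering $I\cap f$. At most three arcs remain, of total length greater than $\ell-54p\ge96p$. One of them has length greater than $30p$, and it has no interior vertex in $I$. Its edges are external. They occur consecutively in $q'$, since no internal edge meets a vertex outside $I$. The resulting subpath $\gamma$ of $q'$ has interior vertices of degree two, because $I_0\subseteq I$. Thus $(q',\gamma)$ is an $I$-shortcut, a contradiction.
\end{proof}

Each $s\in S$ has infinite order, so it acts ergodically on $X$. We may therefore choose $x\notin I$, in an orbit over which $\NN$ is connected, such that for every $s\in S$ the $s$-line through $x$ meets $\pi(V)$ on both sides of $x$. Apply Claim \ref{claim:line} to a segment joining two such points. It gives a vertex $v_s$ above $x$ which is incident to lifts of both $s$-edges at $x$.

There is only one vertex above $x$. Indeed, a simple path between two of them would begin with an external edge, contradicting Claim \ref{claim:line} with $L$ trivial. So the $v_s$ coincide, and this vertex has degree at least $2|S|\ge4$. Then $x\in I_0\subseteq I$, a contradiction. The Bernoulli shift thus has cost at least $1+\varepsilon_0/3$.
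\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:price}]
Few-relator random presentations, with relators of equal length tending to infinity, satisfy the hypotheses of Theorem \ref{thm:bern} asymptotically almost surely \cite{AO}. When $m\ge n-1$, the group has cost $1$ asymptotically almost surely \cite[Theorem A]{DS}. This proves the second assertion.

Let $\Gamma=\langle a,b\mid w\rangle$ satisfy the hypotheses of Theorem \ref{thm:bern}, and let $\kappa>1$ be the cost of its Bernoulli shift. The torsion-free hyperbolic one-relator group $\Gamma*\mathbf F_{n-2}$ has cost $n-1$, by \cite{PW} or by Theorem \ref{thm:main} and \cite{DL}. Its Bernoulli shift restricts to a copy of the Bernoulli shift of $\Gamma$. By additivity of cost over free products \cite[Th\'eor\`eme IV.15]{Ga00}, it has cost $\kappa+n-2>n-1$.
\end{proof}

\end{document}
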